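\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{hypothesis}{Hypothesis}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jap}[1]{\lfloor #1 \rceil}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\dist}{dist}

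\title[Fractional Fluid Approximation of the Boltzmann Equation]{Fractional Fluid Approximation\\ of the Nonlinear Boltzmann Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive fractional diffusion equations from the \emph{nonlinear} hard-sphere Boltzmann equation, globally in time and for data far from equilibrium. The gas lies between two parallel plates with Maxwell's reflection law, and the accommodation coefficient may vanish at grazing incidence. The initial datum is any measurable function between two positive multiples of the wall Maxwellian. We prove that a unique global solution exists when the gap is below a fraction of the mean free path depending only on the wall law and these two multiples, and we determine its large-scale limit in every such regime. For degenerate accommodation and fixed Knudsen number, the limit is a nonlinear equation of fractional order. The other limits are the fractional heat equation, a fast diffusion equation, the heat equation on a logarithmically corrected time scale, and the generalised Reynolds equation. The global bound comes from a large-scale H\"older estimate that the kinetic equation inherits from its fluid limits.
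\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

Kinetic theory explains diffusion by the accumulation of many free flights. When very long flights are frequent enough, the diffusion coefficient is infinite and a fractional Laplacian replaces the usual one. For \emph{linear} kinetic equations this mechanism is well understood~\cite{MMM,Mel,JKO,BMP}, and Bouin and Mouhot~\cite{BM} gave one quantitative treatment for scattering, Fokker-Planck and L\'evy-Fokker-Planck operators. Linear models with several conservation laws are studied in~\cite{HM,BKM}.

The nonlinear Boltzmann equation, from which the subject started, has remained outside this theory. Its equilibria are Gaussian, and for hard spheres its collision frequency is bounded below. Long flights can nevertheless be produced by the geometry: between two close plates, a molecule moving almost parallel to them travels far before it is thermalised. B\"orgers, Greengard and Thomann~\cite{BGT} found the resulting logarithmic anomaly for a gas without collisions, and this setting is among the further directions listed in~\cite{BM}. We treat it here with the full collision operator.

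Take the gap as unit of length. The position is $(x,z)\in\R^2\times[0,1]$, the velocity is $v=(w,v_3)\in\R^2\times\R$, and $\bar v:=(w,-v_3)$. We write the distribution function as $f=\cM h$ with $\cM(v):=(2\pi)^{-3/2}e^{-|v|^2/2}$. The \emph{hard-sphere Boltzmann equation} is
\begin{equation}\label{eq:B}
\partial_th+w\cdot\nabla_xh+v_3\partial_zh=\delta\,Q(h),\qquad Q(h):=Q^+(h)-\nu[h]h,
\end{equation}
where $\delta>0$ is the ratio of the gap to the mean free path and
\[
Q^+(h):=\int h'h'_*\dd\pi_v,\qquad \nu[h]:=\int h_*\dd\pi_v,\qquad {\rm d}\pi_v:=|v-v_*|\cM(v_*)\dd v_*\dd n .
\]
Here ${\rm d}n$ is the uniform probability on $\mathbb S^2$, and $h_*,h',h'_*$ are the values of $h$ at $v_*$ and at $\frac12(v+v_*)\pm\frac12|v-v_*|n$. We denote $\jap{y}:=\sqrt{1+|y|^2}$ and $\nu:=\nu[1]$, so that $\max(1,|v|)\le\nu\lesssim\jap v$. The linearised operator is $Lh:=\int(h+h_*-h'-h'_*)\dd\pi_v$.

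On the wall $z=i\in\{0,1\}$ we impose \emph{Maxwell's reflection law}: for $v$ entering the gas,
\begin{equation}\label{eq:BC}
h(v)=(1-a)h(\bar v)+a\,\sigma_i,\qquad
\sigma_i(t,x)=\sigma_i[h]:=\frac{\int_{\rm out}h\,b\,\cM\dd v}{\int_{\rm out}b\,\cM\dd v},\qquad b:=a|v_3|,
\end{equation}
where the integrals are over the velocities leaving the gas. We call $\sigma_0,\sigma_1$ the \emph{wall densities}. This law conserves mass. A \emph{solution} is a bounded Borel function that satisfies~\eqref{eq:BC} for $t>0$, and~\eqref{eq:B} along every characteristic. The null set $\{v_3=0\}$ is always discarded.

\begin{hypothesis}[Walls]\label{hyp:wall}
The accommodation coefficient $a=a(|v_3|)\in(0,1]$ is Borel, is bounded below by a positive constant outside each neighbourhood of $v_3=0$, and satisfies $a\sim a_0|v_3|^\gamma$ as $v_3\to0$, for some $a_0>0$ and $\gamma\ge0$.
\end{hypothesis}

Constant coefficients have $\gamma=0$. The case $\gamma>0$ describes walls that become mirrors at grazing incidence. An example with $\gamma=2$ is the law $a=1-\exp(-a_0v_3^2)$, used by Soffer~\cite{Sof} for electrons reflected by a slightly rough surface.

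\begin{hypothesis}[Initial data]\label{hyp:data}
The initial datum is Borel and $A^{-1}\le h_{\rm in}\le A$ for some $A\ge1$.
\end{hypothesis}

Both hypotheses are assumed throughout. The number $A$ is arbitrary, and there is no assumption of regularity, decay in $x$, or closeness to a local Maxwellian. Constants, including those in $\lesssim$ and $\asymp$, depend only on $a$ and $A$ unless otherwise stated.

We observe the gas on the horizontal scale $1/\eps$, so the Knudsen number is $\eps/\delta$. For $\eps,\delta,\eta\le\frac13$ define the exponents and the \emph{scaling function}
\begin{equation}\label{eq:theta}
m:=\frac1{1+\gamma},\quad \zeta:=1+m,\qquad
\fd(\eta):=\begin{cases}\eta^{m-1}&\text{when }\gamma>0,\\ |\ln\eta|&\text{when }\gamma=0,\end{cases}\qquad
\theta:=\eps^2\,\fd\big(\max(\eps,\delta)\big).
\end{equation}
The local limits are governed by the linearised Poiseuille problem, for which see~\cite{Cer}.

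\begin{lemma}[Diffusion coefficient]\label{lem:cell}
There is $q_0\in(0,\frac13]$ such that for $q\in(0,q_0]$ the problem
\[
v_3\partial_z\phi+qL\phi=w_1,\qquad \phi(v)=(1-a)\phi(\bar v)\ \text{ for $v$ entering the gas},
\]
has a unique solution $\phi_q(z,v)$ with $|\phi_q|\lesssim\nu/(b+q\nu)$. The function $D(q):=\iint w_1\phi_q\cM\dd z\dd v$ is continuous, $D\asymp\fd$, and $D(q)\sim\kappa\,\fd(q)$ as $q\to0$, where
\[
\kappa:=\int_{\R^2\times\R}\frac{w_1^2\,\cM(w,0)\dd w\dd u}{a_0|u|^{1+\gamma}+\nu(w,0)}\ \text{ when }\gamma>0,\qquad
\kappa:=\frac{2-a_0}{a_0\sqrt{2\pi}}\ \text{ when }\gamma=0 .
\]
\end{lemma}

A \emph{regime} is a sequence of parameters with
\[
\eps\to0,\qquad \delta\to\delta_\infty\in[0,q_0/(2A)],\qquad \delta/\eps\to\lambda\in[0,\infty].
\]
It is \emph{nonlocal} if $\gamma>0$ and $\lambda<\infty$, and \emph{local} otherwise. Let $\rho$ take values in $[\frac1{2A},2A]$. In a local regime we set
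\[
\cA_\rho r:=\nabla\cdot(\sD(\rho)\nabla r),\qquad
\sD(\rho):=\begin{cases}\kappa\rho^{m-1}&\text{when }\delta_\infty=0,\\ D(\delta_\infty\rho)/\fd(\delta_\infty)&\text{when }\delta_\infty>0.\end{cases}
\]
In a nonlocal regime we set $\cA_\rho r(x):={\rm p.v.}\int J_\rho(x,y)(r(y)-r(x))\dd y$, with the symmetric kernel
\begin{equation}\label{eq:J}
J_\rho(x,y):=\frac{c_\lambda}{|x-y|}\int_0^\infty\!\!\int_\R\Sigma(x)\Sigma(y)\exp\Big(-\frac{|x-y|}k\,\overline\Sigma\Big)\cM(k)\dd u\dd k,
\end{equation}
\[
\Sigma(x):=a_0|u|^{1+\gamma}+\lambda\nu(k)\rho(x),\qquad c_\lambda:=\max(1,\lambda)^{1-m}.
\]
Here $\overline\Sigma$ is the mean of $\Sigma$ on the segment $[x,y]$, and $\cM(k),\nu(k)$ are the values at speed $k$.

Let $\cE_\rho(r,\varphi)$ be the symmetric bilinear form of $-\cA_\rho$. Let $\mathsf H:=H^1$ in local regimes and $\mathsf H:=H^{\zeta/2}$ in nonlocal ones. A \emph{weak solution} of $\partial_tr=\cA_\rho r$ on a bounded time interval $I$ satisfies, for some $C_0$,
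\begin{equation}\label{eq:class}
\forall\,y\in\R^2,\qquad\|r\|_{L^2(I;\mathsf H(B(y,1)))}\le C_0\jap y^{m/4},
\end{equation}
and $\iint r\,\partial_t\varphi=\int\cE_\rho(r,\varphi)\dd t$ for all $\varphi\in C_c^\infty(I\times\R^2)$. Initial data are included in this identity in the usual way.

\begin{lemma}[Limit equations]\label{lem:limit}
\emph{(i)} A weak solution of $\partial_t\rho=\cA_\rho\rho$ with values in $[\frac1{2A},2A]$ is determined by its initial datum. If the datum takes values in $[A^{-1},A]$, so does $\rho$.

\emph{(ii)} There is $\beta_0\in(0,\frac12]$ such that every weak solution of $\partial_tr=\cA_\rho r$ on $(t_-,t_+)$ is $C^{\beta_0}$ on $[\frac12(t_-+t_+),t_+]\times B(0,\frac12)$, with norm at most $CC_0$. The constant $C$ depends on $t_+-t_-$ and, in nonlocal regimes, on an upper bound for $\lambda$.
\end{lemma}

\begin{theorem}[Global existence and fluid approximation]\label{thm:main}
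Assume Hypotheses~\ref{hyp:wall}--\ref{hyp:data}. There is $\delta_0>0$, depending only on $a$ and $A$, with the following properties.

\emph{(i)} For $\delta\le\delta_0$, problem~\eqref{eq:B}--\eqref{eq:BC} has a unique global solution, and
\[
(4A)^{-3}\le h\le(4A)^3\qquad\text{for all times}.
\]
The distance of $\sigma_0,\sigma_1$ to $[A^{-1},A]$ tends to zero with $\delta$, uniformly in $t$, $x$ and $h_{\rm in}$.

\emph{(ii)} Consider any regime with $\delta\le\delta_0$, and data $h^{(\eps)}_{\rm in}$ such that $\iint h^{(\eps)}_{\rm in}(x/\eps,z,v)\cM\dd z\dd v$ converges weakly-$*$ in $L^\infty(\R^2)$ to $\rho_{\rm in}$. Let $h_\eps(t,x,z,v):=h^{(\eps)}(t/\theta,x/\eps,z,v)$. Then
\[
h_\eps\longrightarrow\rho\quad\text{in }L^p_{\rm loc}\big([0,\infty)\times\R^2;L^p(\cM\dd z\dd v)\big)\quad\text{for all }p<\infty,
\]
where $\rho$ is the unique weak solution of $\partial_t\rho=\cA_\rho\rho$ with datum $\rho_{\rm in}$ and values in $[\frac1{2A},2A]$. If $\delta\to0$, the convergence is also locally uniform on $\{t>0,\ v_3\ne0\}$, up to the walls. The limit equations are
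\[
\renewcommand{\arraystretch}{1.5}
\begin{array}{ll|l|l}
\multicolumn{2}{l|}{\text{regime}}&\theta\sim&\text{limit}\\ \hline
\gamma>0,&\delta\ll\eps&\eps^\zeta&\partial_t\rho=-\kappa_*(-\Delta)^{\zeta/2}\rho\\
\gamma>0,&\delta\sim\lambda\eps&\eps^\zeta/c_\lambda&\partial_t\rho={\rm p.v.}\int J_\rho(x,y)(\rho(y)-\rho(x))\dd y\\
\gamma>0,&\eps\ll\delta\ll1&\eps^2\delta^{m-1}&\partial_t\rho=\frac\kappa m\Delta\rho^m\\
\gamma=0,&\delta\ll1&\eps^2|\ln\max(\eps,\delta)|&\partial_t\rho=\kappa\Delta\rho\\
\gamma\ge0,&\delta\to\delta_\infty>0&\eps^2\fd(\delta_\infty)&\fd(\delta_\infty)\,\partial_t\rho=\nabla\cdot(D(\delta_\infty\rho)\nabla\rho)
\end{array}
\]
with
\begin{equation}\label{eq:kstar}
\kappa_*:=\int_{\R^2\times\R}\frac{a_0|u|^{1+\gamma}\,w_1^2}{a_0^2|u|^{2+2\gamma}+w_1^2}\,\cM(w,0)\dd w\dd u
=\frac{2^{m/2}\,m\,\Gamma(1+\frac m2)}{a_0^m\cos\frac{\pi m}2}.
\end{equation}
\end{theorem}

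The second line is the limit of a given gas, with Knudsen number $1/\lambda$, as the plates are brought together. There the condition $\delta\le\delta_0$ eventually holds whatever the size of the data. Each molecule undergoes about $\delta/\theta$ collisions per unit of macroscopic time, a number of order $\eps^{-m}$, and these collisions make the limit nonlinear. Every order $\zeta\in(1,2)$ occurs. Soffer's law gives $\zeta=\frac43$ and $m=\frac13$.

To our knowledge this is the first fractional fluid limit of the nonlinear Boltzmann equation. The exponent agrees with the linear theory: $1/|v_3|$ plays the role of the large velocity of~\cite{BM}, with tail exponent $1$, collision exponent $1+\gamma$ and a transport speed of order one (see \cite[Section~9.3]{BM} and~\cite{BMP}). The fourth line extends the collisionless theorem of~\cite{BGT}, with the same constant; see also~\cite{Gol}, and~\cite{Bab} for tubes. Fast diffusion equations have been obtained from relaxation models with suitably chosen equilibria or rates~\cite{DMOS,EMY}. The last line is the generalised Reynolds equation of Fukui and Kaneko~\cite{FK} for plates at rest. Ichim~\cite{Ich} derived a stationary version by a Hilbert expansion.

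The usual fluid limits of~\eqref{eq:B} concern either smooth fluid solutions and prepared data~\cite{Caf}, or small fluctuations around one Maxwellian~\cite{GSR}. Likewise, global solutions in the infinite layer were constructed near a Maxwellian by Chen, Duan and Zhang~\cite{CDZ}, and the theory near vacuum~\cite{IS} relies on decay in space. None of these assumptions holds here.

The main difficulty is the bound in~(i). The equation has no comparison principle, and treating collisions as a perturbation controls the solution only up to times of order $1/\delta$. We use the fluid limits themselves to go further. A bounded solution is, at each large scale, close to a solution of one of the limit equations, and these are H\"older continuous. Iterating over the scales shows that the wall densities at a point are close to their macroscopic average. That average obeys the maximum principle of the limit equation, which closes the bound.

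The iteration is the compactness method of Avellaneda and Lin~\cite{AL}, applied here across a change in the order of the limit equation. We also use velocity averaging~\cite{GLPS} and oscillating test functions~\cite{Tar}. The rescaling of the velocities responsible for long flights is taken from the linear theory~\cite{MMM,BMP,BM}.

Section~\ref{sec:thm} reduces Theorem~\ref{thm:main} to three further lemmas. Section~\ref{sec:constr} constructs the solution, and Sections~\ref{sec:cell} and~\ref{sec:limit} prove Lemmas~\ref{lem:cell} and~\ref{lem:limit}. Section~\ref{sec:fluct} passes to the limit, and Section~\ref{sec:reg} proves the large-scale regularity. Section~\ref{sec:rem} contains final remarks.

\section{Proof of Theorem~\ref{thm:main} (global existence and convergence)}\label{sec:thm}

Set $A_1:=(4A)^3$ and $\beta:=\min(\frac{\beta_0}2,\frac m4)$. A solution on $[0,t_*]$ is \emph{admissible} if
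\[
A_1^{-1}\le h\le A_1\qquad\text{and}\qquad(2A)^{-1}\le\sigma_0,\sigma_1\le2A .
\]

\subsection{Backward trajectories}

Follow the specular billiard trajectory backwards from $(t,x,z,v)$. After a time $\tau$ it is at $(t-\tau,x-\tau w,z_\tau,v_\tau)$ with $v_\tau\in\{v,\bar v\}$. Given a rate $\mu\ge0$, stop it with probability $a$ at each wall hit, at rate $\mu$ in the bulk, and at the latest at time zero. By Duhamel's formula, the solution of
\begin{equation}\label{eq:lin}
(\partial_t+w\cdot\nabla_x+v_3\partial_z)k+\mu k=\mu F,\qquad k(v)=(1-a)k(\bar v)+a\,p_i\ \text{ on the walls},
\end{equation}
is the expectation of the value of $p_i$, $F$ or $k|_{t=0}$ at the stopping point.

Let $\tau_{\rm w}$ be the time at which the walls alone would stop the trajectory, and $j$ the corresponding wall. Hits are spaced by $1/|v_3|$, so $\E\tau_{\rm w}\le1/b$. If $\mu\le C\delta\nu$, a stop in the bulk therefore has probability at most $C\delta\nu/b$. For an admissible solution take $\mu=\delta\nu[h]$ and $F=Q^+(h)/\nu[h]$. This gives
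\begin{equation}\label{eq:renewal}
h(t,x,z,v)=\E\big[\sigma_j(t-\tau_{\rm w},x-\tau_{\rm w}w)\one_{\tau_{\rm w}<t}+h_{\rm in}(x-tw,z_t,v_t)\one_{\tau_{\rm w}\ge t}\big]+O(\delta\nu/b).
\end{equation}
Average this at $z=i$ over the outgoing velocities, with weight $b\cM$. We get the same formula for $\sigma_i(t,x)$, with $v$ random and error $O(\delta)$, which we call the \emph{renewal formula}. In it $|v_3|\tau_{\rm w}$ is a positive integer. Hence $(\tau_{\rm w},\tau_{\rm w}w)$ has an absolutely continuous law on $(0,\infty)\times\R^2$, which depends only on $a$.

\subsection{The three main steps}

Denote $\exc(t):=\sup_{t'\le t,\,x,\,i}\dist(\sigma_i(t',x),[A^{-1},A])$, so that $\exc(0)=0$. The three lemmas below hold for $\delta\le\delta_1$, where $\delta_1>0$ depends only on $a$ and $A$.

\begin{lemma}[Construction of the solution]\label{lem:constr}
Solutions are unique. There are $t_1,C_1>0$ such that an admissible solution on $[0,t_*]$, with $t_*\ge0$ and $\exc(t_*)\le\frac1{4A}$, extends to an admissible solution on $[0,t_*+t_1]$ with $\exc(t_*+t_1)\le\exc(t_*)+C_1\delta$.
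\end{lemma}

The fluid limit is needed for fluctuations of any amplitude $E$, including very small ones.

\begin{lemma}[Limit of the fluctuations]\label{lem:fluct}
Fix a regime, $T>0$ and $C_0\ge1$. Consider along it admissible solutions on $[0,t_0+T/\theta]$ with $t_0\ge0$, points $x_0$, constants $c\in[\frac1{2A},2A]$ and bounded constants $E>0$, all depending on $\eps$. Set
\[
g(t,x,z,v):=\frac{h(t_0+t/\theta,\,x_0+x/\eps,\,z,v)-c}E,\qquad s_i:=\sigma_i[g],
\]
and assume that for all $y,z,v$,
\begin{equation}\label{eq:H}
\|g(\cdot,\cdot,z,v)\|_{L^2((0,T)\times B(y,1))}\le C_0\big(\jap y^\beta+(\eps\nu/b)^\beta\big).
\end{equation}
Let $I:=(\frac T2,T)$. Along a subsequence, $g$, $s_0$ and $s_1$ converge to the same function $r(t,x)$ in $L^2_{\rm loc}(\bar I\times\R^2;L^2(\cM\dd z\dd v))$. It is a weak solution on $I$ of
\[
\partial_tr=\cA_\rho r,\qquad \rho:=\lim c+(\lim E)\,r,
\]
and satisfies~\eqref{eq:class} with constant $C(T)C_0$. If $E=1$ we may take $I=(0,T)$, and the initial datum of $r$ is then the weak limit of $\iint g(0)\cM\dd z\dd v$.
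\end{lemma}

For $R\ge3$ let $\sT(R)$ be the value of $1/\theta$ at $\eps=1/R$. By~\eqref{eq:theta},
\begin{equation}\label{eq:T}
R\le\sT(R)\le R^2,\qquad \ell\,\sT(R)\le\sT(\ell R)\le\ell^2\,\sT(R)\quad\text{for }\ell\ge1 .
\end{equation}
For $P=(t,x)$ let $Z_R(P):=(t-\sT(R),t)\times B(x,R)$. Denote by $(\sigma)_{R,P}$ and $\osc_R(P)$ the mean and the standard deviation of $\sigma_i(t',x')$ over $(t',x',i)\in Z_R(P)\times\{0,1\}$.

\begin{lemma}[Large-scale regularity]\label{lem:reg}
There are $N,R_0$ such that admissible solutions on $[0,t_*]$ satisfy
\begin{equation}\label{eq:camp}
\osc_R(t,x)\le N\big(\sT(R)/t\big)^{\beta/2}
\end{equation}
for $R\ge R_0$ and $\sT(R)\le t\le t_*$. Moreover, fix $\vartheta\in(0,1]$. Along any sequence of admissible solutions and points $P=(t,x)$ with $\delta\to0$, $R\to\infty$ and $\sT(R)\le\vartheta t$,
\begin{equation}\label{eq:point}
\limsup\big|\sigma_i(P)-(\sigma)_{R,P}\big|\lesssim\vartheta^{\beta/2}.
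\end{equation}
\end{lemma}

\subsection{Global existence}

Fix $\iota\in(0,\frac1{4A}]$. We claim that for $\delta$ small, independently of $h_{\rm in}$, repeated use of Lemma~\ref{lem:constr} never produces $\exc>\iota$. This proves~(i).

Otherwise there are a sequence $\delta\to0$, admissible solutions and points $P=(t,x)$ with
\[
\dist(\sigma_i(P),[A^{-1},A])>\iota .
\]
Lemma~\ref{lem:constr} gives $\iota\le C_1\delta(1+t/t_1)$, so $t\to\infty$. Define $\eps\to0$ by $\sT(1/\eps)=t$ and extract a regime. Apply Lemma~\ref{lem:fluct} with $t_0=0$, $x_0=x$ and $T=c=E=1$; then~\eqref{eq:H} holds because $g$ is bounded. The rescaled wall densities converge in $L^2_{\rm loc}([0,1]\times\R^2)$ to a weak solution of $\partial_t\rho=\cA_\rho\rho$, which lies in $[A^{-1},A]$ by Lemma~\ref{lem:limit}.

Fix $\vartheta$ and take $R=\vartheta/\eps$. By~\eqref{eq:T}, the rescaled cylinder $Z_R(P)$ has radius $\vartheta$ and duration between $\vartheta^2$ and $\vartheta$. Thus $\dist((\sigma)_{R,P},[A^{-1},A])\to0$. Now~\eqref{eq:point} gives $\iota\lesssim\vartheta^{\beta/2}$, which is false for $\vartheta$ small.

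\subsection{Convergence}

The global solutions are admissible. Apply Lemma~\ref{lem:fluct} with $t_0=0$, $x_0=0$, $c=E=1$ and any $T$. By Lemma~\ref{lem:limit} the limit is unique, so the whole sequence converges in $L^2_{\rm loc}$, and by boundedness in every $L^p_{\rm loc}$. The operator for $\lambda=0$ is computed in Subsection~\ref{ss:kernel}.

Suppose $\delta\to0$, and let $(t_\eps,x_\eps)\to(t,x)$ with $t>0$. Apply~\eqref{eq:point} at $P=(t_\eps/\theta,x_\eps/\eps)$ with $R=\vartheta/\eps$, and let $\vartheta\to0$. Since $\rho$ is continuous for $t>0$, we get $\sigma_i(P)\to\rho(t,x)$. So the rescaled wall densities converge locally uniformly. Formula~\eqref{eq:renewal} and $\E\tau_{\rm w}\le1/b$ give the same for $h_\eps$. \qed

\section{Proof of Lemma~\ref{lem:constr} (construction of the solution)}\label{sec:constr}

\subsection{Grazing velocities}

Define
\[
\Gamma_q:=\{v:\ b\le q\nu\},\qquad \cK k:=\frac1\nu\int(k'+k'_*+k_*)\dd\pi_v .
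\]
The operator $\cK$ preserves positivity, is symmetric in $L^2(\nu\cM)$, and $\cK1=3$. If $h$ and a constant $c$ lie in $[0,A_1]$, then $h'h'_*-ch_*=(h'-c)h'_*+c(h'_*-c)-c(h_*-c)$ gives
\begin{equation}\label{eq:Qc}
\big|Q(h)+\nu[h](h-c)\big|\le A_1\nu\,\cK|h-c|,\qquad \big|\nu[h]-c\nu\big|\le\nu\,\cK|h-c| .
\end{equation}
The next lemma says that, whatever $v$ is, the other three velocities in a collision are rarely grazing.

\begin{lemma}\label{lem:graz}
For $q\in(0,1]$,
\[
\int_{\Gamma_q}\nu\cM\dd v\lesssim q^m,\qquad \sup_v\cK\one_{\Gamma_q}\lesssim q^m,\qquad \|\one_{\Gamma_q}\cK\|_{L^2(\nu\cM)\to L^2(\nu\cM)}\lesssim q^{m/2}.
\]
\end{lemma}

\begin{proof}
Since $b\asymp\min(|v_3|,|v_3|^{1/m})$, we have $|v_3|\lesssim q^m\jap v$ on $\Gamma_q$. This gives the first bound, and the second for the term $k_*$. Given $v$ and $v_*$, the component $v_3'$ is uniformly distributed on an interval of length $|v-v_*|$. Hence
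\[
|v-v_*|\int\one_{\Gamma_q}(v')\dd n\lesssim q^m(\jap v+\jap{v_*}),
\]
and likewise for $v'_*$. This proves the second bound. Finally $(\cK(\one_{\Gamma_q}k))^2\le\cK\one_{\Gamma_q}\,\cK(k^2)$. Integrating against $\nu\cM$ bounds $\cK\one_{\Gamma_q}$ as an operator, and the third bound follows by duality.
\end{proof}

Let $\eta\le\frac13$, $\omega:=b+\eta\nu$ and $p\in[0,\frac m2]$. Summing over the dyadic values of $b/\nu\le1$, we obtain
\begin{equation}\label{eq:int}
\begin{aligned}
&\sup_v\cK\big((\nu/b)^p\big)\lesssim1,&&\int\big(1+(\eta\nu/b)^p\big)\frac{\nu^2}\omega\cM\dd v\lesssim\fd(\eta),\\
&\int_{\Gamma_\eta}(\eta\nu/b)^p\,\nu\cM\dd v\lesssim\eta^m,\qquad&&\int\frac{\eta^2\nu^4}{\omega^3}\cM\dd v\lesssim\eta^{m-1}.
\end{aligned}
\end{equation}

\subsection{A truncated problem}

Let $\Pi$ be the projection of $\R$ onto $[\frac1{2A},2A]$. We solve, for all times, the problem with $\Pi\sigma_i$ in place of $\sigma_i$ in~\eqref{eq:BC}. Let $\mathcal X$ be the set of Borel functions with values in $[A_1^{-1},A_1]$, and in $[\frac1{3A},3A]$ outside $\Gamma_{\sqrt\delta}$. For $h\in\mathcal X$ and $\delta$ small, Lemma~\ref{lem:graz} gives
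\[
(4A)^{-1}\nu\le\nu[h]\le4A\nu,\qquad(4A)^{-2}\nu\le Q^+(h)\le(4A)^2\nu .
\]
Let $\mathcal Sh$ solve~\eqref{eq:lin} with $\mu=\delta\nu[h]$, $F=Q^+(h)/\nu[h]$, $p_i=\Pi\sigma_i[h]$ and datum $h_{\rm in}$. We have $F\in[A_1^{-1},A_1]$, and outside $\Gamma_{\sqrt\delta}$ a bulk stop has probability $O(\sqrt\delta)$. Thus $\mathcal Sh\in\mathcal X$.

Let $d:=h_1-h_2$ and $\tilde d:=\mathcal Sh_1-\mathcal Sh_2$. Then $\tilde d$ solves~\eqref{eq:lin} with $\mu=\delta\nu[h_1]$, $|F|\lesssim\cK|d|$, $|p_i|\le\sigma_i[|d|]$ and zero datum. For $p>0$ set
\[
n_1(d):=\sup e^{-pt}\cK|d|,\qquad n_2(d):=\sup e^{-pt}\sigma_i[|d|].
\]
Then $e^{-pt}|\tilde d|\le n_2(d)\,\E e^{-p\tau_{\rm w}}+Cn_1(d)\min(1,\delta\nu/b)$. For an outgoing velocity on a wall, $\tau_{\rm w}\ge1/|v_3|$. Taking $p$ large and using~\eqref{eq:int}, we get
\[
n_1(\tilde d)\le3n_2(d)+C\delta^{m/2}n_1(d),\qquad n_2(\tilde d)\le\tfrac14n_2(d)+C\delta\,n_1(d).
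\]
For $\delta$ small, $\mathcal S$ therefore contracts $n_1+12n_2$ by a factor $\frac12$. Since also $e^{-pt}|\tilde d|\lesssim n_1(d)+n_2(d)$, it has a unique fixed point $h\in\mathcal X$, on $[0,\infty)$ and on each $[0,t_*]$. An admissible solution belongs to $\mathcal X$ by~\eqref{eq:renewal}, so it coincides with $h$ on its interval of definition.

\subsection{Continuation and uniqueness}

The renewal formula holds for $h$ with $\Pi\sigma_j$ on the right. Choose $t_1>0$ so that $\tau_{\rm w}\le t_1$ has probability at most $\frac12$ in this formula. The distance to $[A^{-1},A]$ is convex and is not increased by $\Pi$. Hence
\[
\exc(t+t_1)\le\tfrac12\exc(t+t_1)+\tfrac12\exc(t)+C\delta,
\]
which is the required estimate. If $\exc(t_*)\le\frac1{4A}$ and $\delta$ is small, then $\exc(t_*+t_1)\le\frac1{2A}$. The truncation is thus inactive up to $t_*+t_1$.

Let $d$ be the difference of two solutions with the same datum, and $Y(t):=\iiint|d|e^{-|x|}\cM$. The walls do not increase $Y$, and the collision terms differ by $O(\nu|d|+\nu\cK|d|)$. So for every $V\ge1$, with constants depending on the two solutions,
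\[
Y'\lesssim\iiint\nu|d|e^{-|x|}\cM\lesssim VY+e^{-V^2/4}.
\]
Hence $Y(t)\lesssim e^{CVt-V^2/4}$, and $V\to\infty$ gives $Y=0$. \qed

\section{Proof of Lemma~\ref{lem:cell} (the diffusion coefficient)}\label{sec:cell}

Let $\omega:=b+q\nu$ and let $\mathcal T$ be the inverse of $v_3\partial_z+q\nu$ with the boundary condition of the lemma. The backward trajectory has mean lifetime at most $\min(1/b,1/(q\nu))\le2/\omega$. So $|F|\le\nu$ implies $|\mathcal TF|\le2\nu/\omega$. Write $L=\nu-K$, where $|K\phi|\le\nu\cK|\phi|$. If $|\phi|\le\nu/\omega$, then $q\nu/\omega\le(q\nu/b)^{m/2}$ and~\eqref{eq:int} give
\begin{equation}\label{eq:Kphi}
q|K\phi|\le\nu\,\cK(q\nu/\omega)\lesssim q^{m/2}\nu .
\end{equation}
For $q$ small, $\phi=\mathcal T(w_1+qK\phi)$ is thus uniquely solved by a Neumann series in the norm $\sup\omega|\phi|/\nu$. The solution is odd in $w_1$ and even in $w_2$. The difference $\phi_q-\phi_{q'}$ solves the same problem with source $(q'-q)L\phi_{q'}=O(\nu|q'-q|/q')$, so $D$ is continuous.

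Moreover $D(q)=\int w_1^2\,\bar\tau\,\cM\dd v+O(q^{m/2}\fd(q))$ with $\bar\tau:=\int_0^1\mathcal T1\dd z\le2/\omega$. Solving the differential equation in $z$,
\[
\bar\tau=\frac1{q\nu}\Big(1-\frac{a(1-e^{-y})}{y\,(1-(1-a)e^{-y})}\Big),\qquad y:=\frac{q\nu}{|v_3|}.
\]
When $\gamma>0$, put $v_3=q^mu$. Then $a$ and $y$ are both of order $q^{1-m}$, and $q\bar\tau\to(a_0|u|^{1+\gamma}+\nu(w,0))^{-1}$. The region $|v_3|\ge1$ contributes $O(1)$, and dominated convergence in the rest gives $D(q)\sim\kappa q^{m-1}$.

When $\gamma=0$, fix $w$ and $V$ large. The regions $|v_3|\le Vq$ and $|v_3|\ge1/V$ contribute $O(\ln V)$ to the integral in $v_3$. Between them, $|v_3|\bar\tau$ tends uniformly to $(2-a_0)/(2a_0)$ as $V\to\infty$. Dominated convergence in $w$ gives $D(q)\sim\kappa|\ln q|$. In both cases $D\asymp\fd$ after reducing $q_0$. \qed

\section{Proof of Lemma~\ref{lem:limit} (the limit equations)}\label{sec:limit}

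In nonlocal regimes the constants of this section may depend on an upper bound for $\lambda$.

\subsection{The nonlocal kernel}\label{ss:kernel}

Take $k=|w|$ in $\Sigma$. For $u\ne0$, the solution with polynomial growth of
\begin{equation}\label{eq:Psi}
w\cdot\nabla_x\Psi=\Sigma\,(r-\Psi)
\end{equation}
is given by
\[
\Psi(x)-r(x)=\int_0^\infty\Sigma(x-\tau w)\,e^{-\int_0^\tau\Sigma(x-\tau'w)\dd\tau'}\big(r(x-\tau w)-r(x)\big)\dd\tau .
\]
With $y=x-\tau w$ we have ${\rm d}w\dd\tau={\rm d}k\dd y/|x-y|$. If $J^U_\rho$ denotes~\eqref{eq:J} restricted to $k,|u|\le U$, then
\begin{equation}\label{eq:JU}
c_\lambda\int_{|w|,|u|\le U}\Sigma\,(\Psi-r)\,\cM(w,0)\dd w\dd u=\int J^U_\rho(x,y)\big(r(y)-r(x)\big)\dd y .
\end{equation}
Let $J_0$ be the kernel with $\rho$ replaced by $0$. Solving~\eqref{eq:Psi} by Fourier transform and rescaling $u$ by $|\xi|^m$ shows that its operator is $-c_\lambda\kappa_*(-\Delta)^{\zeta/2}$. The closed form in~\eqref{eq:kstar} follows from $\int_0^\infty y^m(1+y^2)^{-1}\dd y=\pi/(2\cos\frac{\pi m}2)$.

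Put $\tau=|x-y|/k$ in~\eqref{eq:J}. We have $\Sigma(x)\asymp\Sigma(y)\asymp\overline\Sigma$, so the product $\Sigma(x)\Sigma(y)e^{-\tau\overline\Sigma}$ is $O(\tau^{-2}e^{-\tau\overline\Sigma/2})$. Integrating in $u$ gives the upper bound below, and keeping only $k\in[1,2]$ gives the lower bound:
\begin{equation}\label{eq:Jbounds}
|x-y|^{-2-\zeta}\one_{|x-y|\le1}\lesssim J_\rho(x,y)\lesssim|x-y|^{-2-\zeta}.
\end{equation}
The derivative of the same product with respect to $\rho$ in a direction $d$ is $O(\lambda\nu\,\mathbf d\,\tau^{-1}e^{-\tau\overline\Sigma/2})$, where $\mathbf d(x,y)$ is the sum of $|d(x)|$, $|d(y)|$ and the mean of $|d|$ on $[x,y]$. This remains true along the segment from $0$ to $\rho$. Since $\tau\nu\ge|x-y|$, we get, with $d=\rho_1-\rho_2$,
\begin{equation}\label{eq:Jdiff}
|J_\rho-J_0|\lesssim|x-y|^{-2-m},\qquad
|J_{\rho_1}-J_{\rho_2}|\lesssim\lambda\,|x-y|^{-2-m}e^{-\lambda|x-y|/(4A)}\,\mathbf d(x,y).
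\end{equation}

\subsection{Maximum principle and uniqueness}

Let $\varpi:=\jap x^{-3/2}$ and let $\|\cdot\|$ be the norm of $L^2(\R^2)$. In nonlocal regimes, splitting at $|x-y|=\jap x/2$ gives $\int J_\rho(x,y)(\varpi(x)-\varpi(y))^2\dd y\lesssim\varpi(x)^2$. We also have
\[
\big(d(x)-d(y)\big)\big(d\varpi^2(x)-d\varpi^2(y)\big)=\big(d\varpi(x)-d\varpi(y)\big)^2-d(x)d(y)\big(\varpi(x)-\varpi(y)\big)^2 .
\]
These two facts, or their local counterparts, give
\begin{equation}\label{eq:weight}
\cE_\rho(d,d\varpi^2)\ge\cE_\rho(d\varpi,d\varpi)-C\|d\varpi\|^2 .
\end{equation}
By~\eqref{eq:class}, a bounded weak solution has $\varpi\rho\in L^2_t\mathsf H$ and $\partial_t(\varpi\rho)\in L^2_t\mathsf H'$, which justifies the tests below. For $d=(\rho-A)_+$ we have $\cE_\rho(\rho,d\varpi^2)\ge\cE_\rho(d,d\varpi^2)$. Hence $\frac{\rm d}{{\rm d}t}\|d\varpi\|^2\lesssim\|d\varpi\|^2$, and $d=0$. The lower bound is proved in the same way.

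Now let $d:=\rho_1-\rho_2$ for two solutions with the same datum. In a nonlocal regime,
\[
\frac12\frac{\rm d}{{\rm d}t}\|d\varpi\|^2+\cE_{\rho_1}(d,d\varpi^2)=(\cE_{\rho_2}-\cE_{\rho_1})(\rho_2,d\varpi^2).
\]
The right-hand side vanishes if $\lambda=0$. Otherwise use~\eqref{eq:Jdiff}, the boundedness of $\rho_2$, and
\[
|d\varpi^2(x)-d\varpi^2(y)|\le\varpi(x)|d\varpi(x)-d\varpi(y)|+|d\varpi(y)|\,|\varpi(x)-\varpi(y)| .
\]
The exponential in~\eqref{eq:Jdiff} absorbs all ratios of weights. Near the diagonal, apply the Cauchy-Schwarz inequality with~\eqref{eq:Jbounds} to the first term, and $|\nabla\varpi|\lesssim\varpi$ to the second. Both leave the kernel $|x-y|^{-1-m}$, which is integrable since $m<1$. The right-hand side is thus at most $C_\lambda\|d\varpi\|\big(\cE_{\rho_1}(d\varpi,d\varpi)^{1/2}+\|d\varpi\|\big)$. By~\eqref{eq:weight} and Gr\"onwall's lemma, $d=0$.

In a local regime let $\Phi'=\sD$ and $V:=\int_0^t(\Phi(\rho_1)-\Phi(\rho_2))$, so that $d=\Delta V$. Testing with $\varpi^2\partial_tV$ and using $\sD\asymp1$ gives
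\[
C^{-1}\|\varpi\partial_tV\|^2+\frac12\frac{\rm d}{{\rm d}t}\|\varpi\nabla V\|^2\le C\|\varpi\partial_tV\|\,\|\varpi\nabla V\| .
\]
Hence $\nabla V=0$ and $d=0$.

\subsection{H\"older continuity}

In local regimes $\sD\asymp1$, and~(ii) is the interior De Giorgi-Nash-Moser estimate for uniformly parabolic equations in divergence form with measurable coefficients~\cite[Chapter~III]{LSU}.

In nonlocal regimes we prove~(ii) with exponent $\frac12$. Write $\partial_tr+c_\lambda\kappa_*(-\Delta)^{\zeta/2}r=\mathcal Rr$, where $\mathcal R$ is the operator with kernel $J_\rho-J_0$. Define
\[
|k|_p:=\|\jap x^{-1-m/2}k\|_{L^p},\qquad \mathcal N_p(k):=|k|_p+\sup_{0<|y|\le1}|y|^{-\zeta/2}|k(\cdot+y)-k|_p .
\]
Since $m<\zeta/2$ and $1+\frac m2<\zeta$, the bounds \eqref{eq:Jbounds}--\eqref{eq:Jdiff} give $|\mathcal Rk|_p\lesssim\mathcal N_p(k)$.

Let $S_t$ be the fractional heat semigroup. Its kernel at time one and the gradient of that kernel are $O(\jap y^{-2-\zeta})$. By scaling and Young's inequality, $\mathcal N_q(S_tk)\lesssim t^{-3/4}|k|_p$ for bounded $t$ and $\frac1p-\frac1q=\frac18$. If $\chi(t)$ is a cutoff vanishing near $t_-$, Duhamel's formula therefore gives
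\[
\mathcal N_q(\chi r(t))\lesssim\int_{t_-}^t(t-t')^{-3/4}\big(|\chi|+|\chi'|\big)\,\mathcal N_p(r(t'))\dd t' .
\]
As $t^{-3/4}\in L^{8/7}_{\rm loc}$, a bound on $\mathcal N_p(r)$ in $L^p_t$ gives a bound on $\mathcal N_q(r)$ in $L^q_t$, on a slightly later interval. We start from $p=2$, which is given by~\eqref{eq:class}, and reach $q=\infty$ in four steps. This is the regularity in $x$. The regularity in $t$ follows from Duhamel's formula and $|S_tk-k|_\infty\lesssim t^{1/2}\mathcal N_\infty(k)$. \qed

\section{Proof of Lemma~\ref{lem:fluct} (limit of the fluctuations)}\label{sec:fluct}

\subsection{Notation}

We work in the rescaled variables, also for $h$ and $\sigma_i$. Put $s:=s_0$, $\tilde g:=g-s$ and $\sQ:=Q(h)/E$. Then $g$ satisfies~\eqref{eq:BC} and
\begin{equation}\label{eq:g}
(\theta\partial_t+\eps w\cdot\nabla_x+v_3\partial_z)g=\delta\sQ .
\end{equation}
Let
\[
\eta:=\max(\delta,\eps)\ \text{ when }\gamma>0,\qquad\eta:=\max(\delta,\eps|\ln\eps|^{1/2})\ \text{ when }\gamma=0,\qquad\omega:=b+\eta\nu .
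\]
Then $\theta\sim\eps^2\fd(\eta)$ and $\theta/\eps\to0$. In local regimes $\eps/\eta\to0$. If $\eta>\delta$, then $\eta^{1+m}\lesssim\theta$.

For a weight $\mu(v)$, let $\|k\|_\mu^2$ be the integral of $k^2\mu\cM$ in $(t,x,z,v)$, with $t\in(0,T)$. We omit the index $\mu=1$. Fix $y$ and a smooth cutoff $\chi(t,x)$, equal to $1$ on $I\times B(y,2)$ and supported in $[0,T]\times B(y,3)$. When $I=(\frac T2,T)$ we take $\chi=0$ at $t=0$. In both cases $\chi g|_{t=0}$ is bounded.

Constants may now depend on $T$. In Subsections~\ref{ss:ent}--\ref{ss:comp} all bounds on squared norms carry the factor $C_0^2\jap y^{2\beta}$, which we omit. By~\eqref{eq:H} and~\eqref{eq:int}, the function $G:=(|g|+|s|)\one_{B(y,3)}$ satisfies
\begin{equation}\label{eq:G}
\|G\|^2\lesssim1,\qquad\eps^2\|\nu G\|^2_{1/\omega}\lesssim\theta,\qquad\|\one_{\Gamma_\eta}G\|_\nu^2\lesssim\eta^m .
\end{equation}
We shall bound
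\[
X:=\|\chi\tilde g\|_\omega^2,\qquad
\cI:=\theta\sup_{t\le T}\iiint\chi^2g^2\cM+\sum_i\big\|\chi(g|_{z=i}-s_i)\big\|_b^2+\delta\|\chi\sQ\|^2_{1/\nu}.
\]

\subsection{The entropy estimate}\label{ss:ent}

Let $H(h):=E^{-2}(h\ln(h/c)-h+c)$. By admissibility, $H(h)\asymp g^2$ and $H''\asymp E^{-2}$. Boltzmann's $H$ theorem and the Cauchy-Schwarz inequality give
\[
-\int H'(h)Q(h)\cM\dd v\gtrsim E^{-2}\iint(h'h'_*-hh_*)^2\dd\pi_v\,\cM\dd v\ge\int\frac{\sQ^2}\nu\cM\dd v .
\]
By convexity and~\eqref{eq:BC}, the entropy flux through the wall $i$ is
\[
\int_{\rm out}|v_3|\big(H(h(v))-H(h(\bar v))\big)\cM\ge\int_{\rm out}b\big(H(h)-H(\sigma_i)\big)\cM\gtrsim\int_{\rm out}b\,(g-s_i)^2\cM .
\]
This also controls the incoming trace, since $g(\bar v)-s_i=(1-a)(g(v)-s_i)$ for $v$ outgoing. The horizontal flux is
\[
\int wH(h)\cM=\int w\big(H(h)-H(\sigma_0)\big)\cM=O\Big(\int\nu|\tilde g|(|g|+|s|)\cM\Big).
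\]
Integrate the entropy identity against $\chi^2$ up to any time $t\le T$. With~\eqref{eq:G} we obtain
\begin{equation}\label{eq:ent}
\cI\lesssim\theta+\sqrt{\theta X}.
\end{equation}

\subsection{The coercivity estimate}

We now prove
\begin{equation}\label{eq:coer}
X+\|\chi(s_1-s)\|^2\lesssim\cI+\theta .
\end{equation}

\subsubsection*{Non-grazing velocities}
Extend $W:=\chi g$ and $p_i:=\chi s_i$ by zero outside $[0,T]$. Let $|\cdot|_2$ now be the norm of $L^2(\R_t\times\R^2_x)$. For each $v$ define
\[
\sS_zk(t,x):=k\Big(t+\frac{\theta z}{v_3},x+\frac{\eps wz}{v_3}\Big),\qquad
\mathsf e(v):=\sup_z|\sS_zW(z,v)-p_0|_2+|\sS_1p_1-p_0|_2 .
\]
The function $z\mapsto\sS_zW(z,v)$ follows a characteristic. It jumps where the time crosses $0$ or $T$. Elsewhere its derivative is $v_3^{-1}\sS_zS$, with $S:=\delta\chi\sQ+g(\theta\partial_t+\eps w\cdot\nabla_x)\chi$ on $[0,T]$. Therefore
\[
\mathsf e(v)^2\lesssim\sum_i|W(i,v)-p_i|_2^2+\frac1{v_3^2}\int_0^1|S|_2^2\dd z+\frac\theta{|v_3|}\sum_{t\in\{0,T\}}\iint W(t)^2\dd x\dd z .
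\]
By~\eqref{eq:G} and $\delta\le\eta$, we have $\|S\|^2_{1/\omega}\lesssim\cI+\theta$. For a fixed small $c_1>0$, we have $b/v_3^2\le1/b\lesssim1/\omega$ outside $\Gamma_{c_1\eta}$. Hence
\begin{equation}\label{eq:err}
\int_{\Gamma_{c_1\eta}^c}b\,\mathsf e^2\cM\dd v\lesssim\cI+\theta .
\end{equation}

It remains to remove the shifts. In the Fourier variables $(\xi_0,\xi)$ of $(t,x)$, the shift $\sS_z$ is multiplication by $e^{iz\varphi}$, with $\varphi:=(\theta\xi_0+\eps w\cdot\xi)/v_3$. Replacing $v$ by $\bar v$ changes the sign of $\varphi$. So $\hat p_1$ is close to both $e^{-i\varphi}\hat p_0$ and $e^{i\varphi}\hat p_0$, and
\begin{equation}\label{eq:sin}
2\,|\hat p_0\sin\varphi|_2\le\mathsf e(v)+\mathsf e(\bar v).
\end{equation}
We claim that, for every $(\xi_0,\xi)$,
\begin{equation}\label{eq:nonres}
\int_{\Gamma_\eta^c}b\min(1,\varphi^2)\cM\dd v\lesssim\int_{\Gamma_{c_1\eta}^c}b\sin^2\!\varphi\;\cM\dd v .
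\end{equation}
For $|v_3|\le2$, use $\min(1,\varphi^2)\lesssim\int_1^2\sin^2(\varphi/k)\dd k$. The map $v_3\mapsto kv_3$ turns $\varphi$ into $\varphi/k$ and changes $b$, $\nu$ and $\cM$ by bounded factors; this fixes $c_1$. The region $|v_3|\ge2$ contributes $O(\min(1,\theta^2\xi_0^2+\eps^2|\xi|^2))$. This is dominated by the contribution of the box $\{|w|\le1\le|v_3|\le2\}$, because $|\theta\xi_0+\eps w\cdot\xi|\ge\theta|\xi_0|+\frac12\eps|\xi|$ on a fixed fraction of the disc $|w|\le1$. The box lies in $\Gamma_\eta^c$ for $\eta$ small, so~\eqref{eq:nonres} follows.

Now $|W(z,v)-p_0|_2$ and $|p_1-p_0|_2$ are both at most $\mathsf e(v)+2|\min(1,|\varphi|)\hat p_0|_2$. Also $\omega\le2b$ outside $\Gamma_\eta$. By \eqref{eq:err}--\eqref{eq:nonres},
\[
\|\one_{\Gamma_\eta^c}\chi\tilde g\|_\omega^2+\|\chi(s_1-s)\|^2\lesssim\cI+\theta .
\]

\subsubsection*{Grazing velocities}
On $\Gamma_\eta$ we have $\omega\le2\eta\nu$. If $\eta>\delta$, then~\eqref{eq:G} bounds this part of $X$ by $C\eta^{1+m}\lesssim\theta$. If $\eta=\delta$ we use the collisions. By~\eqref{eq:Qc} with the constant $\sigma_0$,
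\begin{equation}\label{eq:Qg}
\big|\sQ+\nu[h]\tilde g\big|\lesssim\nu\,\cK|\tilde g|,\qquad\big|\nu[h]-\sigma_0\nu\big|\le E\nu\,\cK|\tilde g| .
\end{equation}
Since $\nu[h]\gtrsim\nu$, Lemma~\ref{lem:graz} gives
\[
\delta\|\one_{\Gamma_\delta}\chi\tilde g\|_\nu^2\lesssim\delta\|\chi\sQ\|_{1/\nu}^2+\delta^{1+m}\|\chi\tilde g\|_\nu^2\le\cI+\delta^mX,
\]
with a constant depending only on $a$ and $A$. As $X$ is finite, the last term is absorbed when $\delta_1$ is small. This proves~\eqref{eq:coer}. Together with~\eqref{eq:ent} it gives
\begin{equation}\label{eq:main}
\cI+X+\|\chi(s_1-s)\|^2\lesssim\theta,\qquad\|\chi\tilde g\|_\nu^2\lesssim\theta/\eta\to0 .
\end{equation}

\subsection{Compactness}\label{ss:comp}

Let $\langle\cdot,\cdot\rangle$ be the scalar product of $L^2(\cM\dd z\dd v)$, and $Y(t,x):=\theta^{-1/2}\langle\omega\tilde g,\tilde g\rangle^{1/2}$. By~\eqref{eq:main}, $Y$ is bounded in $L^2_{\rm loc}(\bar I\times\R^2)$, and by~\eqref{eq:int},
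\begin{equation}\label{eq:Y}
\langle\nu,|\tilde g|\rangle\lesssim\theta Y/\eps .
\end{equation}
Conservation of mass reads
\begin{equation}\label{eq:mass}
\partial_t\langle g,1\rangle+\nabla\cdot j=0,\qquad j:=\frac\eps\theta\langle\tilde g,w\rangle,\qquad|j|\lesssim Y .
\end{equation}
Denote $k^{\rm av}:=\frac12\int_0^1(k(v)+k(\bar v))\dd z$. Let $g_i^{\rm out}$ be the trace on the wall $i$ at whichever of $v,\bar v$ is outgoing. By~\eqref{eq:g} and~\eqref{eq:BC},
\begin{equation}\label{eq:av}
(\theta\partial_t+\eps w\cdot\nabla_x)g^{\rm av}=\frac b2\sum_i(s_i-g_i^{\rm out})+\delta\sQ^{\rm av}.
\end{equation}
Take $\tilde\chi=\chi_1(t)\chi_2(x)$, where $\chi_1\in C_c^\infty(I;[0,1])$ and $\chi_2\in C_c^\infty(B(y,2))$ equals $1$ on $B(y,1)$. By~\eqref{eq:G} and~\eqref{eq:main}, $\tilde S:=(\theta\partial_t+\eps w\cdot\nabla_x)(\tilde\chi g^{\rm av})$ satisfies
\[
\|\tilde S\|^2_{1/\omega}\lesssim\theta\big(1+(\theta/\eps)^2\|\chi_1'\|_\infty^2\big)=\theta(1+o(1)).
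\]
In Fourier variables,
\[
\min\Big(\omega,\frac{|\theta\xi_0+\eps w\cdot\xi|^2}\omega\Big)\big|\widehat{\tilde\chi s}\big|^2\le2\omega\big|\widehat{\tilde\chi\tilde g^{\rm av}}\big|^2+\frac2\omega\big|\widehat{\tilde S}\big|^2 .
\]
Let $|\xi|\ge V$, with $V$ bounded. Integrate over those $|w|\le1$ for which $|\theta\xi_0+\eps w\cdot\xi|\ge\frac12\eps V$, and over $(\eta+\eps V)^m\le|v_3|\le1$. The integral of the minimum against $\cM$ is at least a constant times
\[
\eps^2V^2\,\fd(\eta+\eps V)\asymp\theta\,V^2\,\frac{\fd(\eta+\eps V)}{\fd(\eta)}.
\]
The last ratio tends to $1$ in local regimes, and is at least $(1+V)^{m-1}$ in nonlocal ones. Hence
\[
\limsup\iint_{|\xi|\ge V}|\widehat{\tilde\chi s}|^2\lesssim V^{-\zeta}\qquad\text{for }V\ge1.
\]
Taking $V=|\xi|$ on bounded sets of frequencies also bounds the weak limits of $\tilde\chi s$ in $L^2_t\mathsf H$, independently of $\chi_1$.

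By~\eqref{eq:main}, $\langle g,1\rangle-s\to0$ in $L^2_{\rm loc}(\bar I\times\R^2)$. So the high frequencies of $\tilde\chi\langle g,1\rangle$ are small, and its low frequencies are compact by~\eqref{eq:mass}. Moreover $\langle g,1\rangle$ is bounded in $L^\infty(I;L^2_{\rm loc})$, which excludes concentration at the endpoints of $I$. Along a subsequence it therefore converges in $L^2_{\rm loc}(\bar I\times\R^2)$ to some $r$ satisfying~\eqref{eq:class}. By~\eqref{eq:main}, $g$, $s_0$ and $s_1$ have the same limit, and $\sigma_0\to\rho$. We may also assume $j\rightharpoonup j_\infty$ and $Y\rightharpoonup Y_\infty$. Equation~\eqref{eq:mass} passes to the limit, with its initial datum when $I=(0,T)$. It remains to identify $\nabla\cdot j_\infty$.

\subsection{The flux in local regimes}

Fix a constant $\bar\rho\in[\frac1{2A},2A]$. Set $q:=\eta\bar\rho$ and $\psi(z,v):=\phi_q(z,\bar v)$. Then $-v_3\partial_z\psi+qL\psi=w_1$, and $\psi(v)=(1-a)\psi(\bar v)$ for $v$ outgoing. Test~\eqref{eq:g} against $\psi$. The term on the wall $i$ is $-s_i\int_{\rm out}b\,\psi(\bar v)\cM$, which vanishes because $\psi$ is odd in $w_1$. Since $\sQ=-\sigma_0L\tilde g+E\,Q(\tilde g)$, we find
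\[
j_1+\frac{\eps^2D(q)}\theta\,\partial_{x_1}s
=-\eps\,\partial_t\langle\tilde g,\psi\rangle-\frac{\eps^2}\theta\nabla\cdot\langle w\tilde g,\psi\rangle+\frac{\eps\delta E}\theta\langle Q(\tilde g),\psi\rangle+\frac\eps\theta(q-\delta\sigma_0)\langle\tilde g,L\psi\rangle .
\]
By Lemma~\ref{lem:cell}, $\eps^2D(q)/\theta\to\sD(\bar\rho)$ and $|\psi|\lesssim\nu/\omega\le1/\eta$. By~\eqref{eq:Y}, the first two terms on the right are derivatives of functions of size $O(\eps Y/\eta)$. For the third,
\[
|\langle Q(\tilde g),\psi\rangle|\lesssim\eta^{-1}\langle\nu\tilde g,\tilde g\rangle\le\theta Y^2/\eta^2,
\]
so it is $O(E\eps Y^2/\eta)$. These three terms tend to zero in distributions.

For the last term, \eqref{eq:Kphi} gives $\eta|L\psi|\lesssim\eta\nu^2/\omega+\eta^{m/2}\nu$. By~\eqref{eq:int} it is at most
\[
C\,\Big|\bar\rho-\frac\delta\eta\sigma_0\Big|\;Y\Big(\frac{\eta^{m-1}}{\fd(\eta)}+\eta^m\Big)^{1/2}.
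\]
If $\gamma=0$ and $\delta\to0$, the last factor tends to zero. In the other local regimes it is bounded, and eventually $\eta=\delta$. In all cases, and in the same way for the second component,
\[
|j_\infty+\sD(\bar\rho)\nabla r|\le C|\rho-\bar\rho|\,Y_\infty\quad\text{almost everywhere},
\]
with $C$ independent of $\bar\rho$. This holds for all rational $\bar\rho$ outside one null set. Letting $\bar\rho\to\rho(t,x)$ gives $j_\infty=-\sD(\rho)\nabla r$.

\subsection{The flux in nonlocal regimes}

Now $\eta=O(\eps)$ and $\eps^\zeta/\theta\to c_\lambda$. Put $v_3=\eps^mu$, so that $b/\eps\to a_0|u|^{1+\gamma}$ locally uniformly. By~\eqref{eq:main}, $\tilde g$ is bounded in $L^2_{\rm loc}({\rm d}t\dd x\dd z\dd w\dd u)$. Let $\Psi$ be the weak limit of $g^{\rm av}$ in these variables. For almost every $(w,u)$ it has polynomial growth in $x$, by~\eqref{eq:H}.

A bounded set in $(w,u)$ is contained in some $\Gamma_{C\eps}$. By Lemma~\ref{lem:graz} and~\eqref{eq:main},
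\[
\eps^{-m}\big\|\one_{\Gamma_{C\eps}}\chi\,\cK|\tilde g|\big\|_\nu^2\le C'\|\chi\tilde g\|_\nu^2\to0 .
\]
Thus $\cK|\tilde g|\to0$ in $L^2_{\rm loc}$ in the new variables. By~\eqref{eq:Qg}, $\sQ$ is bounded in $L^2_{\rm loc}$ and $\sQ^{\rm av}\rightharpoonup\rho\,\nu(w,0)(r-\Psi)$.

On compact subsets of $\{u\ne0\}$, the traces of $g$ are bounded in $L^2$ by~\eqref{eq:H}. On such sets, \eqref{eq:g} shows that the values of $g$ at two heights differ by $O(\eps^{1-m})$ in distributions. On the walls, $g(v)-g(\bar v)=\pm a(g_i^{\rm out}-s_i)\to0$, because $a\to0$. So $g_i^{\rm out}\rightharpoonup\Psi$. Dividing~\eqref{eq:av} by $\eps$ and passing to the limit, we see that $\Psi$ solves~\eqref{eq:Psi}.

Next, $j=(\eps^\zeta/\theta)\int w\,\tilde g^{\rm av}\cM(w,\eps^mu)\dd w\dd u$. By the Cauchy-Schwarz inequality, the region $\max(|w|,|u|)>U$ contributes at most $C_\lambda Y(U^{-\gamma}+o(1))^{1/2}$. Therefore
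\[
j_\infty=\lim_{U\to\infty}c_\lambda\int_{|w|,|u|\le U}w\,\Psi\,\cM(w,0)\dd w\dd u,
\]
where the term in $r$ has vanished by parity. For a test function $\varphi$, \eqref{eq:Psi}, \eqref{eq:JU} and the symmetry of $J_\rho^U$ give
\[
\iint j_\infty\cdot\nabla\varphi=-\lim_{U\to\infty}\frac12\iiint J^U_\rho(x,y)\big(r(x)-r(y)\big)\big(\varphi(x)-\varphi(y)\big)=-\int\cE_\rho(r,\varphi)\dd t .
\]
The last step is dominated convergence, using~\eqref{eq:class} and~\eqref{eq:Jbounds}. \qed

\section{Proof of Lemma~\ref{lem:reg} (large-scale regularity)}\label{sec:reg}

Extend $h$ and $\sigma_i$ by the constant $2A_1$ for $t<0$. Say that $({\rm C}_R)$ holds if~\eqref{eq:camp} holds for all $x$ and all $t\in(0,t_*]$. When $N\ge2A_1$, inequality~\eqref{eq:camp} is trivial for $t\le\sT(R)$, so $({\rm C}_R)$ holds for $R$ large.

We argue by downward induction on $R$. For $\vartheta\in(0,\frac14]$ and $\vartheta R\ge3$, the \emph{step of ratio $\vartheta$} at $(\delta,R)$ is the following statement:
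\begin{quote}
for every admissible solution and every $N\ge2A_1\vartheta^{-\beta}$, if $({\rm C}_{R'})$ holds for all $R'\ge R$, then $({\rm C}_{\vartheta R})$ holds.
\end{quote}
Assume its hypothesis, fix $P_1=(t_1,x_1)$ with $0<t_1\le t_*$, and put $E:=N(\sT(R)/t_1)^{\beta/2}$. By~\eqref{eq:T} it suffices to prove
\begin{equation}\label{eq:goal}
\osc_{\vartheta R}(P_1)\le\vartheta^\beta E .
\end{equation}
This is trivial if $E>2A_1\vartheta^{-\beta}$. So we assume $E\le2A_1\vartheta^{-\beta}$, which implies $\sT(R)\le t_1$. In the original variables set
\[
\eps:=1/R,\qquad c:=(\sigma)_{R,P_1},\qquad g:=(h-c)/E,\qquad s_i:=(\sigma_i-c)/E .
\]
We first check~\eqref{eq:H}, with $C_0$ independent of $N$ and $\vartheta$.

\subsection{Growth of the wall densities}

For $P=(t,x)$ with $t\le t_1$, let $|k|_P$ be the quadratic mean of $k$ on $Z_R(P)$, and let $\ell=\ell(P):=1+(t_1-t)/\sT(R)+|x-x_1|/R$. We claim that
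\begin{equation}\label{eq:growth}
|s_i|_P\lesssim\ell(P)^\beta .
\end{equation}
Suppose $t\ge t_1/2$. For $R'\ge R$, both $\osc_{R'}(P)$ and $\osc_{R'}(P_1)$ are at most $2E(R'/R)^\beta$. The means over two nested cylinders of comparable volume differ by at most a constant times the oscillation on the larger one. Go dyadically from $Z_R(P)$ up to $Z_{\ell R}(P)$. By~\eqref{eq:T} this cylinder lies in $Z_{2\ell R}(P_1)$. Then go dyadically down to $Z_R(P_1)$. Summing the geometric series gives~\eqref{eq:growth}.

If $t<t_1/2$, then $\ell\ge t_1/(2\sT(R))$, so $E\ell^\beta\gtrsim N\ge1$. In that case~\eqref{eq:growth} follows from $|\sigma_i-c|\le2A_1$.

\subsection{Growth of the solution}

By~\eqref{eq:Qc} and $\nu[h]\ge\nu/A_1$, the function $|g|$ is a subsolution of~\eqref{eq:lin} with $\mu=\delta\nu/A_1$, $F=A_1^2\cK|g|$ and $p_i=|s_i|$. The extended values at negative times dominate $|g|$ at time zero, so we may let the trajectory continue past time zero. With $\tau$ its stopping time and $P_\tau:=(t-\tau,x-\tau w)$,
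\[
|g(P,z,v)|\le\E\big[|s_j|(P_\tau)\one_{\rm wall}+A_1^2\,\cK|g|(P_\tau,z_\tau,v_\tau)\one_{\rm bulk}\big].
\]
This also holds for $t<0$. The law of the stopped trajectory does not depend on $P$. By Minkowski's inequality the same bound therefore holds for $G(P,z,v):=|g(\cdot,z,v)|_P$, with $|s_j|_{P_\tau}$ and $\cK G$ on the right.

Let $U:=\sup\cK G/\ell^\beta$, which is finite because $g$ is bounded. Since $\sT(R)\ge R$, we have $\E\,\ell(P_\tau)\le\ell(P)+2\eps\nu/b$. A bulk stop has probability at most $\min(1,\delta\nu/b)$. By~\eqref{eq:growth} and the Cauchy-Schwarz and Jensen inequalities,
\[
G\lesssim\big(\ell^\beta+(\eps\nu/b)^\beta\big)\big(1+U\min(1,\delta\nu/b)^{1/2}\big).
\]
Bound the last square root by $(\delta\nu/b)^\beta$ and apply $\cK$. As $2\beta\le m/2$, \eqref{eq:int} gives $U\lesssim1+\delta^\beta U$. For $\delta$ small we get $U\lesssim1$, and then
\[
G\lesssim\ell^\beta+(\eps\nu/b)^\beta .
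\]
This contains~\eqref{eq:H} for $T=1$, $t_0=t_1-\sT(R)$ and $x_0=x_1$, with $C_0$ depending only on $a$ and $A$.

\subsection{Improvement of the oscillation}

Fix $\vartheta$, and suppose that~\eqref{eq:goal} fails along a sequence with $\delta\to0$ and $R\to\infty$. Extract a regime and apply Lemma~\ref{lem:fluct}. The rescaled cylinder $Z_{\vartheta R}(P_1)$ has radius $\vartheta$, ends at time $1$, and has duration between $\vartheta^2$ and $\vartheta$. By Lemma~\ref{lem:limit}-(ii),
\[
\vartheta^\beta\le\limsup\frac{\osc_{\vartheta R}(P_1)}E\le C\vartheta^{\beta_0}.
\]
Here $C$ depends only on $a$, $A$ and, in nonlocal regimes, an upper bound for $\lambda=\lim\delta R$. As $\beta<\beta_0$, this is impossible for $\vartheta$ small. We use this twice.
\begin{enumerate}
\item Sequences with $\delta R\to\infty$ give local regimes. So there are $\vartheta_1$, $\Lambda$ and $\delta_1$ such that the step of ratio $\vartheta_1$ holds whenever $\delta\le\delta_1$ and $R\ge\Lambda/\delta$.
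\item With this $\Lambda$ fixed, there are $\vartheta_2$ and $R_0$ such that the step of ratio $\vartheta_2$ holds whenever $R_0\le R\le\Lambda/\delta$.
\end{enumerate}
Reduce $\delta_1$ so that $\vartheta_2\Lambda/\delta_1\ge R_0$. By~(1) and induction, $({\rm C}_R)$ holds for $R\ge\Lambda/\delta$ with $N_1:=2A_1\vartheta_1^{-\beta}$. Since $\osc_R\le\vartheta_2^{-2}\osc_{R/\vartheta_2}$, it holds for $R\ge\vartheta_2\Lambda/\delta$ with $N:=\vartheta_2^{-3}N_1$. By~(2) and induction, it holds with this $N$ for all $R\ge R_0$. This proves~\eqref{eq:camp}.

\subsection{From averages to pointwise values}

Consider a sequence as in~\eqref{eq:point}, so that $t\to\infty$. Summing~\eqref{eq:camp} over the dyadic scales between $R_0$ and $R$, and using~\eqref{eq:T},
\[
\big|(\sigma)_{R_0,P}-(\sigma)_{R,P}\big|\lesssim\vartheta^{\beta/2}.
\]
Also $\osc_{R'}(P)\to0$ for each fixed $R'\ge R_0$. So the bounded functions $\sigma_j(P+\cdot)-(\sigma)_{R_0,P}$ tend to zero in $L^2_{\rm loc}((-\infty,0)\times\R^2)$. The renewal formula averages them against a fixed absolutely continuous law, with an error $O(\delta+\mathbb P(\tau_{\rm w}\ge t))$. Hence $\sigma_i(P)-(\sigma)_{R_0,P}\to0$, which proves~\eqref{eq:point}. \qed

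\section{Remarks and extensions}\label{sec:rem}

\subsection{The nonlinear fractional equation}

The kernel~\eqref{eq:J} describes flights that are almost parallel to the plates. Such flights begin and end at the rate $\Sigma$, which is the sum of a wall rate and a collision rate proportional to the density. By~\eqref{eq:Psi}--\eqref{eq:JU}, for constant $\rho$ the symbol of $-\cA_\rho$ is
\[
c_\lambda\int_{\R^2\times\R}\frac{\Sigma\,(w\cdot\xi)^2}{\Sigma^2+(w\cdot\xi)^2}\,\cM(w,0)\dd w\dd u .
\]
For $\lambda>0$ it behaves like $c_\lambda\kappa_*|\xi|^\zeta$ at high frequency and like $c_\lambda\kappa(\lambda\rho)^{m-1}|\xi|^2$ at low frequency. The second line of Theorem~\ref{thm:main} thus connects the first to the third. The transport is fractional below the mean free path and diffusive above it.

\subsection{What remains open}

Unlike the linear results of~\cite{BM}, Theorem~\ref{thm:main} gives no rate of convergence, and $\delta_0$ is not explicit. The positive lower bound on $h_{\rm in}$ is used for the coercivity at grazing velocities and for the ellipticity of the limits, so data with vacuum are not covered. Finally, $\delta\le\delta_0$ is a real restriction in the last line of the table: the gas must be dilute on the scale of the gap. In the four other lines it is automatic in the limit.

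\end{document}
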